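\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\mathrm{vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Best constants for Riesz transforms on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constants for the edge Riesz transform in the class of weighted graphs with bounded Laplacian. If the weighted degree is at most $M$, the best $\ell^p$ constant is $(M/2)^{1/p-1/2}/(p-1)$ for $1<p\le2$, and the best weak type $(1,1)$ constant is $\sqrt{2M}$. Replacing $M$ by the local degree, we extend the sharp $\ell^p$ inequality to all weighted graphs. This removes the boundedness assumption from the gradient estimates of Chen, Coulhon and Hua. Finally, we show that the best constant in the Coulhon--Duong inequality on complete Riemannian manifolds is $1/(p-1)$, and that the known weak type constant $2$ is optimal.
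\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $1<p\le2$, the vector Riesz transform on $\R^n$ has $L^p$ norm at most $2/(p-1)$ in every dimension \cite{BW95}. Coulhon and Duong \cite{CD03} conjectured that in this range
\begin{equation}\label{eq:CD}
\||\nabla f|\|_{L^p(X)}\le C_p\|\Delta_X^{1/2}f\|_{L^p(X)},\qquad \forall f\in\mathcal C_0^\infty(X),
\end{equation}
holds on every complete Riemannian manifold $X$, where $\Delta_X\geq 0$ is the Laplace--Beltrami operator. This was recently proved by R.~Chen, Jiang, B.~Li and H.-Q.~Li \cite{CJLL26}. They adapted the obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS26}, obtained a weak type $(1,1)$ estimate with constant $2$, and interpolated.

On graphs, earlier results such as \cite{Rus00,Dun08} require some form of volume doubling. L.~Chen, Coulhon and Hua \cite{CCH20} showed that without it the analogue of \eqref{eq:CD} fails for the usual gradient on vertices. For the gradient on edges and any bounded Laplacian, they proved two consequences of \eqref{eq:CD}: a multiplicative inequality and a gradient estimate for the heat semigroup. Wang \cite{Wan26} then showed, by the obstacle method, that the edge Riesz transform of a normalized Laplacian is of weak type $(1,1)$ with constant $2$, hence bounded on $\ell^p$ for $1<p\le2$.

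In this paper we find the best constants in these Riesz inequalities, and we prove the sharp $\ell^p$ inequality without assuming that the Laplacian is bounded.

\subsection{Setting}
All functions are real-valued. A \emph{weighted graph} $G=(V,E,\nu,\mu)$ is a connected, locally finite graph without loops, with weights $\nu_x>0$ on vertices and $\mu_e=\mu_{xy}>0$ on edges $e=\{x,y\}$. We put $\mu_{xy}=0$ if $x,y$ are not neighbors. Each edge is counted once and carries a fixed orientation, and $D_ef$ is the difference of $f$ along $e$. We write $\|\cdot\|_p$ for the norm of $\ell^p(V,\nu)$ and $\mathcal C_0(V)$ for the finitely supported functions.

The Laplacian $\Delta$ is the self-adjoint operator on $\ell^2(V,\nu)$ associated with the closure of the form $\sum_e\mu_e|D_ef|^2$ on $\mathcal C_0(V)$. It acts by
$$
\Delta f(x)=\frac1{\nu_x}\sum_y\mu_{xy}(f(x)-f(y)).
$$
Set $d_x:=\nu_x^{-1}\sum_y\mu_{xy}$. The Laplacian is bounded if and only if
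\begin{equation}\label{BLap}\tag{$BLap$}
M:=\sup_{x\in V}d_x<\infty .
\end{equation}
For the normalized Laplacian, $d_x\equiv1$. The Riesz transform is the strong limit
$$
\cR=D\Delta^{-1/2}:=\lim_{\eps\to0^+}D(\Delta^{1/2}+\eps)^{-1}.
$$
It is a contraction from $\ell^2(V,\nu)$ to $\ell^2(E,\mu)$, and $\cR\Delta^{1/2}f=Df$. The transform $\cR_X=\nabla\Delta_X^{-1/2}$ on a manifold is defined in the same way.

When \eqref{BLap} is not assumed, we use the local quantities
$$
M_e:=\max\{d_x,d_y\},\qquad \rho_e:=(2/M_e)^{1/2},\qquad \sigma_e:=\mu_e\rho_e^2,\qquad e=\{x,y\}.
$$
Up to a constant factor, the $\rho_e$ are the edge lengths of Huang's intrinsic metric \cite{Hua11}. They satisfy $\frac12\sum_{e\ni x}\sigma_e\le\nu_x$. For $F\in\R^E$ put
$$
\|F\|_{p,\star}:=\Big(\sum_e\sigma_e\Big|\frac{F(e)}{\rho_e}\Big|^p\Big)^{1/p}
=\Big(\sum_e\mu_e\Big(\frac{M_e}2\Big)^{\frac p2-1}|F(e)|^p\Big)^{1/p}.
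$$
Under \eqref{BLap}, for $p\le 2$,
\begin{equation}\label{eq:compare}
\|F\|_{\ell^p(E,\mu)}\le (M/2)^{\frac1p-\frac12}\|F\|_{p,\star}.
\end{equation}

\subsection{Main results}
We begin with bounded Laplacians.

\begin{thm}\label{thm:bounded}
Let $G$ be a weighted graph satisfying \eqref{BLap} and let $g\in\ell^2(V,\nu)$. Then, for $1<p\le2$ and $\lambda>0$,
\begin{align}
\|\cR g\|_{\ell^p(E,\mu)}&\le\frac{(M/2)^{\frac1p-\frac12}}{p-1}\,\|g\|_p,\label{eq:strong}\\
\mu\{e:|\cR g(e)|>\lambda\}&\le\frac{\sqrt{2M}}{\lambda}\,\|g\|_1.\label{eq:weak}
\end{align}
For every $M$ and $p$ both constants are best possible, even among weighted paths with vertex set $\N=\{0,1,\dots\}$.
\end{thm}

For normalized Laplacians, \eqref{eq:weak} lowers the constant in \cite{Wan26} from $2$ to $\sqrt2$. The range of $p$ cannot be enlarged, since $\cR$ may be unbounded for all $p>2$, see \cite{Fen25}.

The next theorem makes no assumption on the graph.

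\begin{thm}\label{thm:general}
Let $G$ be any weighted graph and $1<p\le2$. Then
\begin{equation}\label{eq:general}
\|\cR g\|_{p,\star}\le\frac1{p-1}\|g\|_p,\qquad\forall g\in\ell^2(V,\nu).
\end{equation}
Moreover, for $f\in\mathcal C_0(V)$ and $t>0$,
\begin{align}
\|Df\|_{p,\star}^2&\le\frac1{p-1}\|f\|_p\|\Delta f\|_p,\label{eq:MI}\\
\|De^{-t\Delta}f\|_{p,\star}&\le C_p\,t^{-1/2}\|f\|_p,\label{eq:G}
\end{align}
where $C_p$ depends only on $p$. The constants in \eqref{eq:general} and \eqref{eq:MI} are best possible.
\end{thm}

By \eqref{eq:compare}, the estimates \eqref{eq:MI} and \eqref{eq:G} contain \cite[Theorem~1.1]{CCH20}. For unbounded Laplacians we also obtain weak type $(1,1)$, but we do not determine its best constant; see Remark~\ref{rem:weak}.

Finally, we turn to manifolds.

\begin{thm}\label{thm:manifold}
Let $X$ be a complete Riemannian manifold and $1<p\le2$. Then
\begin{equation}\label{eq:manifold}
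\||\cR_Xg|\|_{L^p}\le\frac1{p-1}\|g\|_{L^p},\qquad\forall g\in L^2(X).
\end{equation}
This constant is best possible, even among complete non-compact surfaces of revolution. So is the constant $2$ in the estimate $\lambda\,\vol\{|\cR_Xg|>\lambda\}\le2\|g\|_{L^1}$ of \cite{CJLL26}.
\end{thm}

For $X=\R^n$, \eqref{eq:manifold} halves the bound quoted above. We do not claim that it is sharp for this particular manifold.

The proofs start from two known tools. One is the obstacle decomposition of \cite{OSS26,CJLL26,Wan26}. The other is Burkholder's weak type function \cite{Bur84,Bur89}, together with the fact that an average of its dilates is his $L^p$ function, see \cite{Ose12}. A different Bellman function was used in \cite{BHV26} to find the weak type norm of a single coordinate Riesz transform.

We show that the obstacle decomposition gives Burkholder's inequality without loss. On a manifold this is short (Section~\ref{s:manifold}), because the gradient of a function vanishes on its zero set. On a graph it does not vanish there, and discarding the edges that leave the support costs a factor $2^{1/p-1/2}$. We pay for these edges instead with the mass that $\Delta^{1/2}$ moves out of the support. In Section~\ref{s:bounded} this is done by the factorization $4-\Delta=(2+\Delta^{1/2})(2-\Delta^{1/2})$. In Section~\ref{s:unbounded} it is done by the convexity of the obstacle solution with respect to the level. The extremal examples of Section~\ref{s:sharp} approximate Bessel operators whose dimension tends to zero.

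\section{Preliminaries}\label{s:prelim}

For $\lambda>0$ and $b,s,t\ge0$ set
$$
\psi_\lambda(s):=2\lambda s-\lambda^2+(\lambda-s)_+^2,\qquad \Phi(b,t):=b^2-(b-t)_+^2 .
$$
Then $0\le\psi_\lambda(s)\le2\lambda s$, and $\psi_\lambda(s)=s^2$ for $s\le\lambda$. The function $\Phi$ is nondecreasing in each variable and concave in $t$, and $\Phi(b,0)=0$. Hence it is subadditive in $t$, and
\begin{equation}\label{eq:jensen}
\sum_i\pi_i\Phi(b,t_i)\le\Phi\Big(b,\sum_i\pi_it_i\Big)\qquad\text{if }\pi_i\ge0,\ \sum_i\pi_i\le1 .
\end{equation}

The first lemma is the part of Burkholder's method that we need.

\begin{lemma}\label{lem:burk}
Let $s,t$ be nonnegative measurable functions on a $\sigma$-finite measure space, and put
$$
I(\lambda):=\int\min\{t,(\lambda-s)_+\}^2,\qquad J(\lambda):=\int\psi_\lambda(s).
$$
\begin{enumerate}[(a)]
\item If $s\in L^1$ and $I(\lambda)\le J(\lambda)$, then $\int\min\{t,\lambda\}^2\le2\lambda\|s\|_{L^1}$.
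\item If $1<p<2$, $s\in L^p$ and $\int_0^\infty I(\lambda)\lambda^{p-3}d\lambda\le\int_0^\infty J(\lambda)\lambda^{p-3}d\lambda$, then $\|t\|_{L^p}\le(p-1)^{-1}\|s\|_{L^p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For numbers $s,t\ge0$,
$$
U_\lambda(s,t):=\min\{t,(\lambda-s)_+\}^2-\psi_\lambda(s)=
\begin{cases}t^2-s^2,&s+t\le\lambda,\\ \lambda^2-2\lambda s,&s+t>\lambda.\end{cases}
$$
Thus $U_\lambda(s,t)\ge\min\{t,\lambda\}^2-2\lambda s$, which gives (a). Next, $\int_0^\infty\psi_\lambda(s)\lambda^{p-3}d\lambda$ is a finite multiple of $s^p$, and
$$
\int_0^\infty U_\lambda(s,t)\lambda^{p-3}d\lambda=\frac2{p(2-p)}(s+t)^{p-1}\Big(t-\frac s{p-1}\Big).
$$
So (b) follows from Tonelli's theorem and the inequality
$$
p^{2-p}(s+t)^{p-1}\Big(t-\frac s{p-1}\Big)\ge t^p-\frac{s^p}{(p-1)^p}.
$$
To check the latter, assume $s+t=1$ and let $F(s)$ be the left side minus the right side. At $s_0=1-1/p$ we have $F=F'=0$ and $F''>0$, and $F''$ is decreasing on $(0,1)$. Also $F(1)\ge0$, because $p^{2-p}(p-1)^{p-1}\le(2-p)p+(p-1)^2=1$. Hence $F\ge0$ on $[0,1]$.
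\end{proof}

We now reduce the problem to finite matrices. Let $W\subset V$ be finite and let $E_W$ be the set of edges with both ends in $W$. On $\ell^2(W,\nu)$ consider
$$
Lf(x):=c_xf(x)-\frac1{\nu_x}\sum_{y\in W}\mu_{xy}f(y),
$$
where either $c_x=d_x$ (the \emph{Dirichlet} choice) or $c_x=\nu_x^{-1}\sum_{y\in W}\mu_{xy}$ (the \emph{free} choice). For $\eps>0$ put
$$
B:=L^{1/2},\qquad A:=B+\eps .
$$
In both cases
\begin{equation}\label{eq:energy}
\sum_{e\in E_W}\mu_e|D_ef|^2\le\|Bf\|_2^2\le\|Af\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:limit}
For $g\in\ell^2(V,\nu)$ and $e\in E$,
$$
\cR g(e)=\lim_{\eps\to0^+}\lim_{W\uparrow V}D_e\big(A^{-1}(g|_W)\big).
$$
This holds for the Dirichlet choice on any graph, and for the free choice under \eqref{BLap}.
\end{lemma}

\begin{proof}
Extend functions on $W$ by zero. In the Dirichlet case, $(1+L)^{-1}(g|_W)$ is the projection of $(1+\Delta)^{-1}g$, for the form norm, onto the functions supported in $W$. In the free case, $\|L\|\le2M$, and $Lf=\Delta f$ for $f\in\mathcal C_0(V)$ once $W$ is large. In both cases $(1+L)^{-1}\one_W\to(1+\Delta)^{-1}$ strongly. It remains to note that $(\sqrt a+\eps)^{-1}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+a)^{-1}$ without constant term.
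\end{proof}

By Fatou's lemma, it is therefore enough to estimate $Dw$ on $E_W$, where $w=A^{-1}g$ and $g\in\R^W$. We write matrix entries so that $Af(y)=\sum_xA(y,x)f(x)$.

\begin{lemma}\label{lem:matrix}
We have $A\one\ge\eps$, and $A(y,x)\le0$ for $x\ne y$. For $e=\{x,y\}\in E_W$,
\begin{equation}\label{eq:kernel}
-A(y,x)\ge\frac{\mu_e}{2\nu_y\sqrt{M_e}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $t>0$ and expand $(t+L)^{-1}$ in a Neumann series around its diagonal part. All terms have nonnegative entries, and the term of first order gives $(t+L)^{-1}(y,x)\ge\mu_e\nu_y^{-1}(t+M_e)^{-2}$. The assertions follow from $L\one\ge0$, the formula
$$
B=\frac1\pi\int_0^\infty t^{-1/2}(t+L)^{-1}L\,dt=\frac1\pi\int_0^\infty t^{-1/2}\big(1-t(t+L)^{-1}\big)\,dt,
$$
and $\frac1\pi\int_0^\infty t^{1/2}(t+M_e)^{-2}dt=\frac12M_e^{-1/2}$.
\end{proof}

Here is the obstacle decomposition. We shall need its dependence on the level.

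\begin{lemma}\label{lem:obstacle}
Let $0\le g\in\R^W$. For each $\lambda>0$ there is $u=u_\lambda\ge0$ such that $m:=g-Au$ satisfies
$$
m=\lambda\ \text{on }\{u>0\},\qquad g\le m\le\lambda\ \text{on }\{u=0\},\qquad\|m\|_1\le\|g\|_1 .
$$
For each $x$, the function $\lambda\mapsto u_\lambda(x)$ is convex and nonincreasing, and vanishes for $\lambda\ge\max g$.
\end{lemma}

\begin{proof}
The set $\mathcal S_\lambda:=\{u\ge0:Au\ge g-\lambda\}$ is closed and contains all large constants. It is stable under pointwise minimum, since the off-diagonal entries of $A$ are nonpositive. So it has a least element $u_\lambda$, and $m\le\lambda$. If $u_\lambda(x)>0$ and $m(x)<\lambda$, we could lower $u_\lambda(x)$ and stay in $\mathcal S_\lambda$, which is impossible. Where $u_\lambda=0$ we have $Au_\lambda\le0$, that is, $m\ge g$. Also $\|g\|_1-\|m\|_1=\langle u_\lambda,A\one\rangle\ge0$.

Finally, $\mathcal S_\lambda$ increases with $\lambda$ and contains $0$ for $\lambda\ge\max g$, and the set $\{(\lambda,u):u\in\mathcal S_\lambda\}$ is convex. This gives the last assertion.
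\end{proof}

Now let $g\in\R^W$ be arbitrary and $w:=A^{-1}g$. Apply Lemma~\ref{lem:obstacle} to $g_1:=g_+$ and $g_2:=(-g)_+$ to get $u_1,m_1$ and $u_2,m_2$. Set
$$
v_\lambda:=w-u_1+u_2,\qquad z_\lambda:=u_1+u_2,\qquad b_\lambda:=(\lambda-|g|)_+ .
$$
Then $z_\lambda(y)=0$ implies $\lambda\ge|g(y)|$, and
\begin{equation}\label{eq:triangle}
|D_ew|\le|D_ev_\lambda|+z_\lambda(x)+z_\lambda(x'),\qquad e=\{x,x'\}\in E_W .
\end{equation}
Define
$$
S_\lambda(y):=\begin{cases}b_\lambda(y)^2,&z_\lambda(y)>0,\\ \Phi\big(b_\lambda(y),-Az_\lambda(y)\big),&z_\lambda(y)=0.\end{cases}
$$

\begin{prop}\label{prop:level}
For every $\lambda>0$,
\begin{equation}\label{eq:level}
\sum_{e\in E_W}\mu_e|D_ev_\lambda|^2+\sum_{y\in W}\nu_yS_\lambda(y)\le\sum_{y\in W}\nu_y\psi_\lambda(|g(y)|).
\end{equation}
\end{prop}

\begin{proof}
Let $S_i:=(\lambda-g_i)_+^2-(\lambda-m_i)^2$. Then $S_i\ge0$ and
\begin{equation}\label{eq:identity}
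m_i^2+S_i=\psi_\lambda(g_i)+2\lambda(m_i-g_i).
\end{equation}
The last term has nonpositive integral. Since $Av_\lambda=m_1-m_2$ and $m_i\ge0$, \eqref{eq:energy} bounds the first sum in \eqref{eq:level} by $\|m_1\|_2^2+\|m_2\|_2^2$. As $\psi_\lambda(g_1)+\psi_\lambda(g_2)=\psi_\lambda(|g|)$, it remains to check that $S_1+S_2\ge S_\lambda$.

Where $u_i>0$, we have $S_i=(\lambda-g_i)_+^2\ge b_\lambda^2$. Where $u_1=u_2=0$, we have $S_i=\Phi(\lambda-g_i,-Au_i)\ge\Phi(b_\lambda,-Au_i)$, and we conclude by subadditivity.
\end{proof}

\section{A coupling argument for bounded Laplacians}\label{s:bounded}

Replacing $\nu$ by $c\nu$ replaces $M$ by $M/c$ and $\cR$ by $\sqrt c\,\cR$. The inequalities \eqref{eq:strong} and \eqref{eq:weak} are invariant under this change, so we may assume that $M=2$. In this section we use the free choice of $L$.

The following lemma is a substitute for the locality of the gradient.

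\begin{lemma}\label{lem:coupling}
There are numbers $\pi(y,e)\ge0$, for $y\in W$ and $e\in E_W$, such that
\begin{equation}\label{eq:marginals}
\sum_e\pi(y,e)\le1,\qquad\sum_y\nu_y\pi(y,e)=\mu_e,
\end{equation}
and such that, for every $z\ge0$ and every $y$ with $z(y)=0$,
\begin{equation}\label{eq:local}
\sum_{e=\{x,x'\}}\pi(y,e)\big(z(x)+z(x')\big)\le-Az(y).
\end{equation}
\end{lemma}

\begin{proof}
Since $L\one=0$, we have $B\one=0$. The off-diagonal entries of $B$ are nonpositive. Hence the self-adjoint operator $T:=2(2+B)^{-1}$ satisfies $T\one=\one$ and, by a Neumann series, has nonnegative entries. For $F\in\R^{E_W}$ put $\overline F(x):=\frac1{2\nu_x}\sum_{e\ni x}\mu_eF(e)$, and define $\pi$ by
$$
\sum_e\pi(y,e)F(e)=T\overline F(y).
$$
Then \eqref{eq:marginals} follows from $\overline\one=c_x/2\le1$ and $\langle T\overline F,\one\rangle=\langle\overline F,\one\rangle=\sum_e\mu_eF(e)$.

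For $F(\{x,x'\})=z(x)+z(x')$ we have
$$
2\overline F=2cz-Lz\le(4-L)z=(2+B)(2-B)z .
$$
Applying $T$ gives $T\overline F\le2z-Bz$. At a zero of $z$, the right side equals $-Az$.
\end{proof}

\begin{proof}[\bf Proof of \eqref{eq:strong} and \eqref{eq:weak}]
If $a,b,t,\zeta\ge0$ and $t\le a+\zeta$, then with $t':=\min\{t,b\}$,
$$
t'^2=(t'-\zeta)_+^2+\Phi(t',\zeta)\le a^2+\Phi(b,\zeta).
$$
Put $\zeta_e:=z_\lambda(x)+z_\lambda(x')$ for $e=\{x,x'\}$. By \eqref{eq:triangle},
$$
\min\{|D_ew|,b_\lambda(y)\}^2\le|D_ev_\lambda|^2+\Phi(b_\lambda(y),\zeta_e).
$$
Moreover $\sum_e\pi(y,e)\Phi(b_\lambda(y),\zeta_e)\le S_\lambda(y)$. Indeed, if $z_\lambda(y)>0$ this follows from $\Phi(b,\cdot)\le b^2$, and if $z_\lambda(y)=0$ it follows from \eqref{eq:jensen} and \eqref{eq:local}. So \eqref{eq:marginals} and Proposition~\ref{prop:level} give, for all $\lambda>0$,
\begin{equation}\label{eq:coupled}
\sum_{y,e}\nu_y\pi(y,e)\min\{|D_ew|,b_\lambda(y)\}^2\le\sum_y\nu_y\psi_\lambda(|g(y)|).
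\end{equation}

Consider the measure space formed by the pairs $(y,e)$, with mass $\nu_y\pi(y,e)$, and by one extra point $(y,\partial)$ for each $y$, with mass $\nu_y(1-\sum_e\pi(y,e))$. Define
$$
s(y,\cdot)=|g(y)|,\qquad t(y,e)=|D_ew|,\qquad t(y,\partial)=0 .
$$
Then \eqref{eq:coupled} reads $I(\lambda)\le J(\lambda)$. By Lemma~\ref{lem:burk} and \eqref{eq:marginals}, for $1<p<2$,
$$
\|Dw\|_{\ell^p(E_W,\mu)}\le\frac{\|g\|_p}{p-1},\qquad\sum_{e\in E_W}\mu_e\min\{|D_ew|,\lambda\}^2\le2\lambda\|g\|_1 .
$$
Lemma~\ref{lem:limit} and Fatou's lemma conclude the proof, the case $p=2$ being clear.
\end{proof}

\section{Unbounded Laplacians}\label{s:unbounded}

When the edge lengths vary, we couple each edge only with its two ends. Our estimate at a fixed level $\lambda$ then has a small deficit. The next lemma shows that the deficit disappears after integration in $\lambda$.

\begin{lemma}\label{lem:convex}
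Let $p>1$, $t\ge0$ and $0\le s\le\lambda_0<\lambda_1$. Let $\zeta$ be positive, convex and nonincreasing on $(\lambda_0,\lambda_1)$, with limit $0$ at $\lambda_1$. Write $b=\lambda-s$. Then
$$
\int_{\lambda_0}^{\lambda_1}\Big[2(t-\zeta)_+^2+\Phi\big(b,\zeta/\sqrt2\big)-\min\{t,b\}^2\Big]\lambda^{p-3}\,d\lambda\ge0 .
$$
\end{lemma}

\begin{proof}
For $r\ge0$,
$$
k(r):=1+\inf_{\eta\ge0}\big[2(\eta-r)_+^2-\min\{\eta,1\}^2\big]=
\begin{cases}1-2r^2,&r\le1/2,\\2(1-r)_+^2,&r\ge1/2,\end{cases}
$$
the infimum being attained at $\eta=\min\{2r,1\}$. So the bracket in the statement is at least $b^2n(\zeta/b)$, where
$$
n(r):=k(r)-(1-r/\sqrt2)_+^2 .
$$
On $[0,\frac12]$ we have $n(r)=\sqrt2r-\frac52r^2\ge0$. On $[\frac12,\infty)$ we compare $\sqrt2(1-r)_+$ with $(1-r/\sqrt2)_+$. We find that $n\ge0$ on $[0,r_*]$ and $n\le0$ on $[r_*,\infty)$, where $r_*=2-\sqrt2$. Furthermore,
$$
\int_0^\infty n(r)\,dr=\frac12-\frac{\sqrt2}3>0 .
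$$

The function $r(\lambda)=\zeta(\lambda)/(\lambda-s)$ is a product of positive, convex, nonincreasing functions. It is thus convex, and it decreases strictly from some $r_0\le\infty$ to $0$. Its inverse $\Lambda$ is convex and decreasing on $(0,r_0)$. Since $(\lambda-s)^2\lambda^{p-3}=(1-s/\lambda)^2\lambda^{p-1}$ increases with $\lambda$, the function
$$
H:=(\Lambda-s)^2\Lambda^{p-3}|\Lambda'|\,\one_{(0,r_0)}
$$
is nonnegative and nonincreasing on $(0,\infty)$; here $\Lambda'$ is the right derivative. After the change of variables $\lambda=\Lambda(r)$, our integral is at least $\int_0^\infty nH\,dr\ge H(r_*)\int_0^\infty n\,dr\ge0$.
\end{proof}

\begin{proof}[\bf Proof of \eqref{eq:general}, \eqref{eq:MI} and \eqref{eq:G}]
For \eqref{eq:general} we may assume $p<2$, and we use the Dirichlet choice of $L$. For an ordered pair $(y,x)$ with $e=\{x,y\}\in E_W$, set
$$
\pi(y,x):=\frac{\sigma_e}{2\nu_y},\qquad t(y,x):=\frac{|D_ew|}{\rho_e},\qquad\zeta_\lambda(y,x):=\frac{z_\lambda(x)}{\rho_e}.
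$$
Then $\sum_x\pi(y,x)\le1$, and \eqref{eq:kernel} reads $-A(y,x)\ge\pi(y,x)/(\sqrt2\rho_e)$. By \eqref{eq:jensen},
\begin{equation}\label{eq:slack}
S_\lambda(y)\ge\sum_x\pi(y,x)\,\Phi\big(b_\lambda(y),\zeta_\lambda(y,x)/\sqrt2\big)\qquad\text{if }z_\lambda(y)=0 .
\end{equation}
Omitting the argument $(y,x)$ on the right, define
$$
\Theta_\lambda(y,x):=\begin{cases}
b_\lambda(y)^2,&z_\lambda(y)>0,\\
t^2,&z_\lambda(y)=z_\lambda(x)=0,\\
2(t-\zeta_\lambda)_+^2+\Phi\big(b_\lambda(y),\zeta_\lambda/\sqrt2\big),&z_\lambda(y)=0<z_\lambda(x).
\end{cases}
$$
We claim that
\begin{equation}\label{eq:theta}
\sum_{(y,x)}\nu_y\pi(y,x)\Theta_\lambda(y,x)\le\sum_y\nu_y\psi_\lambda(|g(y)|).
\end{equation}
By \eqref{eq:slack}, the terms $b_\lambda^2$ and $\Phi$ contribute at most $\sum_y\nu_yS_\lambda(y)$. An edge with $z_\lambda=0$ at both ends contributes $\sigma_et^2=\mu_e|D_ev_\lambda|^2$. For an edge with $z_\lambda=0$ at exactly one end, the remaining contribution is $\sigma_e(t-\zeta_\lambda)_+^2$, which is at most $\mu_e|D_ev_\lambda|^2$ by \eqref{eq:triangle}. So \eqref{eq:theta} follows from Proposition~\ref{prop:level}.

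Fix $(y,x)$. In the first two cases of its definition, $\Theta_\lambda\ge\min\{t,b_\lambda(y)\}^2$. By Lemma~\ref{lem:obstacle}, the levels $\lambda$ in the third case form a possibly empty interval, with endpoints $\lambda_1\ge\lambda_0\ge|g(y)|$. On it $\zeta_\lambda$ is convex and nonincreasing, and tends to $0$ at $\lambda_1$. Lemma~\ref{lem:convex} with $s=|g(y)|$ therefore yields
$$
\int_0^\infty\min\{t,b_\lambda(y)\}^2\lambda^{p-3}d\lambda\le\int_0^\infty\Theta_\lambda(y,x)\lambda^{p-3}d\lambda .
$$
Together with \eqref{eq:theta}, this is the hypothesis of Lemma~\ref{lem:burk}(b). The measure space consists of the pairs $(y,x)$, with mass $\nu_y\pi(y,x)=\sigma_e/2$, completed by extra points as in Section~\ref{s:bounded}. Hence $\sum_{e\in E_W}\sigma_e|D_ew/\rho_e|^p\le(p-1)^{-p}\|g\|_p^p$, and \eqref{eq:general} follows from Lemma~\ref{lem:limit}.

To get \eqref{eq:G}, take $g=\Delta^{1/2}e^{-t\Delta}f$ in \eqref{eq:general}. The analyticity of symmetric sub-Markovian semigroups on $\ell^p$ \cite{Ste70} gives $\|g\|_p\le C_pt^{-1/2}\|f\|_p$.

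For \eqref{eq:MI} we follow the H\"older argument of \cite{CD03,Dun08,CCH20}, keeping track of the constant. Let $h:=|f|^{p-1}\operatorname{sgn}f$ and $\phi_e^p:=\frac12(|f(x)|^p+|f(y)|^p)$ for $e=\{x,y\}$. If $D_ef\neq0$, Jensen's inequality gives
$$
\frac{D_eh}{D_ef}=(p-1)\int_0^1|\theta f(x)+(1-\theta)f(y)|^{p-2}d\theta\ge(p-1)\phi_e^{p-2}.
$$
Summing over these edges,
$$
(p-1)\sum_e\mu_e|D_ef|^2\phi_e^{p-2}\le\langle\Delta f,h\rangle\le\|\Delta f\|_p\|f\|_p^{p-1}.
$$
Also $\sum_e\sigma_e\phi_e^p\le\|f\|_p^p$. Now \eqref{eq:MI} follows from H\"older's inequality in the form
$$
\|Df\|_{p,\star}^p\le\Big(\sum_e\mu_e|D_ef|^2\phi_e^{p-2}\Big)^{\frac p2}\Big(\sum_e\sigma_e\phi_e^p\Big)^{1-\frac p2}.\qedhere
$$
\end{proof}

\begin{example}\label{ex:MI}
The constant in \eqref{eq:MI} is optimal. On $\Z$ take $\mu_{n,n+1}=e^{\tau(n+1/2)}$ and $\nu_n=e^{\tau n}\cosh(\tau/2)$, so that $d_n\equiv2$. Let $f(n)=e^{-\tau n/p}\one_{[0,N]}(n)$. For $0<n<N$,
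$$
\nu_nf(n)^p=\cosh\frac\tau2,\qquad\mu_{n,n+1}|f(n+1)-f(n)|^p=\Big(2\sinh\frac\tau{2p}\Big)^p,
$$
$$
\Delta f(n)=2\Big(1-\frac{\cosh(\tau/p-\tau/2)}{\cosh(\tau/2)}\Big)f(n).
$$
The boundary terms are bounded in $N$. Letting $N\to\infty$ and then $\tau\to0^+$, we see that $\|Df\|_{p,\star}^2/(\|f\|_p\|\Delta f\|_p)$ tends to $1/(p-1)$.
\end{example}

\begin{rem}\label{rem:weak}
The argument of \cite{Wan26} gives a weak type estimate on every graph. The edges meeting $\{z_\lambda>0\}$ have $\sigma$-measure at most $2\|g\|_1/\lambda$. On the other edges $Dw=Dv_\lambda$, and $\sum_e\mu_e|D_ev_\lambda|^2\le\lambda\|g\|_1$. Taking $\lambda=\sqrt2\lambda'$, we get
$$
\sigma\{e:|\cR g(e)|>\lambda'\rho_e\}\le\frac{2\sqrt2}{\lambda'}\|g\|_1 .
$$
We do not know whether $2\sqrt2$ can be replaced by $2$ here.
\end{rem}

\section{Riemannian manifolds}\label{s:manifold}

Let $X$ be a complete Riemannian manifold and $A:=\Delta_X^{1/2}+\eps$, with domain $W^{1,2}(X)$. The next lemma is essentially \cite[Theorem~1.3]{CJLL26}. We include a short version of the penalization argument used there.

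\begin{lemma}\label{lem:obstacleX}
Let $0\le g\in L^1\cap L^2$ and $\lambda>0$. There is $0\le u\in W^{1,2}(X)$ such that $m:=g-Au$ satisfies $m=\lambda$ a.e.\ on $\{u>0\}$, $g\le m\le\lambda$ a.e.\ on $\{u=0\}$, and $\|m\|_{L^1}\le\|g\|_{L^1}$.
\end{lemma}

\begin{proof}
By subordination, $e^{-t\Delta_X^{1/2}}$ is sub-Markovian. Hence $(n+A)^{-1}$ is positive, with norm at most $1/(n+\eps)$ on $L^1$ and $L^2$. So
$$
\mathcal T_nu:=(n+A)^{-1}\big(g+(nu-\lambda)_+\big)
$$
is an order-preserving strict contraction of the positive cone of $L^1\cap L^2$. Its fixed point $u_n$ satisfies $Au_n+m_n=g$, where $m_n=\min\{nu_n,\lambda\}$. From $\int nu_n\le\int g+\int(nu_n-\lambda)_+$ we get $\|m_n\|_{L^1}\le\|g\|_{L^1}$.

Since $\mathcal T_{n+1}u_n\le u_n$, the $u_n$ decrease to some $u\ge0$. A subsequence of $(m_n)$ converges weakly in $L^2$ to some $m$, with $0\le m\le\lambda$ and $\|m\|_{L^1}\le\|g\|_{L^1}$. As $A$ is closed, $Au=g-m$. On $\{u>0\}$ we have $m=\lambda$, because $m_n\ge\min\{nu,\lambda\}$. On $\{u=0\}$ we have $Au=\lim_{t\to0^+}t^{-1}(u-e^{-tA}u)\le0$.
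\end{proof}

\begin{proof}[\bf Proof of \eqref{eq:manifold}]
By density we may assume $g\in L^1\cap L^2$, and we may assume $p<2$. Let $w=A^{-1}g$. Apply Lemma~\ref{lem:obstacleX} to $g_1=g_+$ and $g_2=(-g)_+$, and put $\Omega:=\{u_1+u_2>0\}$. Integrating \eqref{eq:identity} as in Proposition~\ref{prop:level}, we get
$$
\|m_1-m_2\|_{L^2}^2+\int_\Omega(\lambda-|g|)_+^2\le\int_X\psi_\lambda(|g|).
$$
The gradient of $u_i$ vanishes a.e.\ on $\{u_i=0\}$. Hence $\nabla w=\nabla A^{-1}(m_1-m_2)$ a.e.\ outside $\Omega$, and $\int_{X\setminus\Omega}|\nabla w|^2\le\|m_1-m_2\|_{L^2}^2$. It follows that
$$
\int_X\min\{|\nabla w|,(\lambda-|g|)_+\}^2\le\int_X\psi_\lambda(|g|),\qquad\forall\lambda>0 .
$$
Apply Lemma~\ref{lem:burk}(b), then let $\eps\to0^+$ and use Fatou's lemma.
\end{proof}

\section{Optimality of the constants}\label{s:sharp}

We treat graphs and manifolds together. Fix $1<p\le2$, with conjugate exponent $p'$. Let $K_p$ and $K_1$ be constants for which one of the following holds.
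\begin{enumerate}[(i)]
\item On every weighted path on $\N$ satisfying \eqref{BLap}, the inequalities \eqref{eq:strong} and \eqref{eq:weak} hold with constants $K_p(M/2)^{1/p-1/2}$ and $K_1(M/2)^{1/2}$.
\item On every complete non-compact surface of revolution, $\cR_X$ has $L^p$ norm at most $K_p$ and weak type $(1,1)$ norm at most $K_1$.
\end{enumerate}
We shall prove that $K_p\ge1/(p-1)$ and $K_1\ge2$. The two bounds are derived independently of each other. By scaling, this settles every value of $M$.

Fix $0<\alpha<1$. On $(0,\infty)$ we use a variable $s$, with Lebesgue measure, and a second variable $x$ defined by $s=x^\alpha/\alpha$. Put $a:=x^{\alpha-1}$, so that $ds=a\,dx$. The functions
$$
h_\xi:=\xi^{-\alpha/2}e^{-x^2/4\xi},\qquad\xi>0,
$$
solve the Bessel heat equation $\partial_\xi h=\partial_s(a^2\partial_sh)$, and $a^2\partial_sh_\xi$ vanishes at $s=0$. Let $\kappa$ be one of the measures
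$$
\delta_1,\qquad\text{or}\qquad\xi^{\gamma-1}\one_{\{\xi>1\}}d\xi\quad\text{with }0<\gamma<\frac\alpha{2p'} .
$$
Define
$$
g:=\int h_\xi\,\kappa(d\xi),\qquad Y:=\frac1{\sqrt\pi}\int\!\!\int_0^\infty\eta^{-1/2}|\partial_xh_{\xi+\eta}|\,d\eta\,\kappa(d\xi).
$$
The function $g$ is positive, bounded and decreasing, and lies in $L^p(ds)$. The function $Y$ is positive and continuous. Formally, $Y$ is the modulus of the Bessel Riesz transform of $g$.

\begin{lemma}\label{lem:transfer}
We have $\|Y\|_{L^p}\le K_p\|g\|_{L^p}$. If $\kappa=\delta_1$, then for all $\lambda>0$,
$$
\lambda\int_0^\infty\min\{1,Y/\lambda\}^2\,ds\le K_1\|g\|_{L^1}.
$$
\end{lemma}

\begin{proof}
{\it Step 1: the paths and the surfaces.} Let $\theta:[0,\infty)\to(0,1]$ be continuous with $\inf\theta>0$, and let $0<\tau<1$. Define
$$
x_0=\tau,\qquad s_n=x_n^\alpha/\alpha,\qquad x_{n+1}=x_n+\tau/\theta(s_n).
$$
Put $s_{-1}=0$ and $I_n=(s_{n-1},s_n)$. Give the vertex $n$ and the edge $\{n,n+1\}$ the weights
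$$
\nu_n:=|I_n|,\qquad\mu_n:=\tau^{-2}\theta(s_n)^2\min\{\nu_n,\nu_{n+1}\}.
$$
This path satisfies $M\le2\tau^{-2}$. We identify functions on $\N$ with functions of $s$ that are constant on each $I_n$. As $\tau\to0$, uniformly for $s_n$ in a compact subset of $(0,\infty)$, we have $\nu_n\sim\nu_{n+1}\sim\tau a/\theta$, with $a$ and $\theta$ evaluated at $s_n$. Hence
\begin{equation}\label{eq:asymp}
\tau\mu_n\sim\theta a,\qquad\tau^2\mu_n\sim\theta^2\nu_n,\qquad\mu_n^{-1}\sim a^{-2}\nu_n .
\end{equation}

To get a surface, choose for $n\ge1$ a closed interval $J_n\subset I_n$ of length $(1-\tau)\tau^2\mu_n$. Choose a smooth positive function $\tilde a(s)$ such that $\tilde a^2=4\pi s$ near $0$ and, for $n\geq1$,
$$
\tilde a=\tau\mu_n\ \text{on }J_n,\qquad\int_{I_n\setminus J_n}\tilde a^{-2}ds\le\tau/\mu_n .
$$
The metric $\tilde a^{-2}ds^2+\tilde a^2d\varphi^2$, with $\varphi\in\R/\Z$, is smooth at the pole and has area element $ds\,d\varphi$. It is complete, because each $J_n$ is a flat cylinder of length $(1-\tau)\tau$.

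Put $r_\tau:=\sum_n\mu_n^{-1}\delta_{s_n}$ for the path and $r_\tau:=\tilde a^{-2}ds$ for the surface. By \eqref{eq:asymp}, in both cases $r_\tau\to a^{-2}ds$ vaguely on $(0,\infty)$.

\smallskip
{\it Step 2: convergence of the resolvents.} This is a simple case of the continuity principle for Krein strings, cf.\ \cite{Kas75}. Let $g_\tau$ be obtained by averaging $g$ over each $I_n$. It is nonincreasing, and its $L^q$ norms do not exceed those of $g$. For $t>0$, on the path or on the surface, put
$$
u_\tau:=(t+\Delta)^{-1}g_\tau,\qquad F_{\tau,t}(s):=\int_0^s(g_\tau-tu_\tau).
$$
Summation by parts, or the divergence theorem, gives $du_\tau=-F_{\tau,t}\,dr_\tau$.

We have $F_{\tau,t}\ge0$. Indeed, $F_{\tau,t}(s)=\int g_\tau(\one_{(0,s)}-\chi)$, where $\chi=t(t+\Delta)^{-1}\one_{(0,s)}$ satisfies $0\le\chi\le1$ and $\int\chi\le s$, and $g_\tau$ is nonnegative and nonincreasing. (On the path, argue at $s=s_n$ and interpolate linearly.) So $u_\tau$ is nonincreasing. Moreover $tu_\tau$ is bounded in $L^2\cap L^\infty$, and the $F_{\tau,t}$ are Lipschitz with constant $\|g\|_{L^\infty}$.

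By the theorems of Helly and Arzel\`a--Ascoli, every sequence $\tau\to0$ has a subsequence along which $u_\tau\to u$ pointwise and $F_{\tau,t}\to F_t$ locally uniformly. The limits satisfy
\begin{equation}\label{eq:system}
u\in L^2\cap L^\infty,\qquad F_t(s)=\int_0^s(g-tu),\qquad\partial_su=-a^{-2}F_t .
\end{equation}
This system has at most one solution. Indeed, the difference $v$ of two solutions satisfies
$$
v(s)=v(0)+t\int_0^sa^{-2}(s')\int_0^{s'}v(s'')\,ds''\,ds' .
$$
By iteration, $v$ is $v(0)$ times a function that is at least $1$, and $v\in L^2$ forces $v=0$. One solution of \eqref{eq:system} is $u=\int\!\int_0^\infty e^{-t\eta}h_{\xi+\eta}\,d\eta\,\kappa(d\xi)$. Therefore the whole family $F_{\tau,t}$ converges locally uniformly to $F_t=a|\partial_xu|$, and
\begin{equation}\label{eq:flux}
\frac1\pi\int_0^\infty t^{-1/2}F_t\,dt=aY .
\end{equation}

\smallskip
{\it Step 3: the lower bound.} Let $Z$ denote $\tau^{-1}|\cR g_\tau|$ on the edge $\{n,n+1\}$, to which we assign the mass $\tau^2\mu_n$. On the surface, let $Z$ denote $|\cR_Xg_\tau|$ on the cylinder $J_n$, which has area $(1-\tau)\tau^2\mu_n$. Since $M\le2\tau^{-2}$, either of (i) and (ii) gives, for these measures,
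\begin{equation}\label{eq:Z}
\|Z\|_{L^p}\le K_p\|g\|_{L^p},\qquad\|Z\|_{L^{1,\infty}}\le K_1\|g\|_{L^1}.
\end{equation}
By the spectral theorem, $\cR=\frac1\pi\int_0^\infty t^{-1/2}D(t+\Delta)^{-1}dt$ as a strongly convergent improper integral, and likewise for $\cR_X$. Hence
$$
Z=\frac1{\tau\mu_n}\cdot\frac1\pi\int_0^\infty t^{-1/2}F_{\tau,t}(s)\,dt,
$$
with $s=s_n$ on the path and $s\in J_n$ on the surface.

Fix a compact interval $J\subset(0,\infty)$ and $0<\beta<1$. By Dini's theorem, the integral \eqref{eq:flux} converges uniformly on $J$. Since $F_{\tau,t}\ge0$, we may restrict $t$ to a large compact interval and use Step 2 with dominated convergence. Together with \eqref{eq:asymp}, this shows that for small $\tau$,
$$
Z\ge\beta\,Y/\theta\quad\text{on the edges, or cylinders, lying over }J .
$$
By \eqref{eq:asymp}, their masses converge to the measure $\theta^2ds$ on $J$.

Taking $\theta\equiv1$ in \eqref{eq:Z} gives $\beta^p\int_JY^pds\le K_p^p\|g\|_{L^p}^p$. Taking $\theta=\min\{1,Y/\lambda\}$ on $J$ gives $Z\ge\beta\lambda$ there, so $\beta\lambda\int_J\theta^2ds\le K_1\|g\|_{L^1}$. Let $\beta\uparrow1$ and $J\uparrow(0,\infty)$.
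\end{proof}

\begin{proof}[\bf End of the proofs of Theorems \ref{thm:bounded}, \ref{thm:general} and \ref{thm:manifold}]
We have
$$
Y=\int_1^\infty k(\xi)\frac x{2\xi}h_\xi\,d\xi,\qquad k(\xi):=\frac1{\sqrt\pi}\int_{[1,\xi)}(\xi-\xi')^{-1/2}\kappa(d\xi').
$$
We shall use the identity $\int_0^\infty\xi^{-\beta-1}e^{-x^2/4\xi}d\xi=\Gamma(\beta)(x/2)^{-2\beta}$, valid for $\beta>0$.

First let $\kappa=\xi^{\gamma-1}\one_{\{\xi>1\}}d\xi$. Then $k(\xi)\sim\frac{\Gamma(\gamma)}{\Gamma(\gamma+1/2)}\xi^{\gamma-1/2}$ as $\xi\to\infty$. Hence, as $x\to\infty$,
$$
g\sim\Gamma\Big(\frac\alpha2-\gamma\Big)\Big(\frac x2\Big)^{2\gamma-\alpha},\qquad
Y\sim\frac{\Gamma(\gamma)\,\Gamma(\frac{1+\alpha}2-\gamma)}{\Gamma(\gamma+\frac12)}\Big(\frac x2\Big)^{2\gamma-\alpha},
$$
uniformly for $\gamma$ near $\alpha/(2p')$. As $\gamma\uparrow\alpha/(2p')$, the functions $g$ stay uniformly bounded, while $\|g\|_{L^p}\to\infty$. So only large $x$ matter, and Lemma~\ref{lem:transfer} gives
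$$
K_p\ge\frac{\Gamma(\frac\alpha{2p'})\,\Gamma(\frac12+\frac\alpha{2p})}{\Gamma(\frac\alpha{2p})\,\Gamma(\frac12+\frac\alpha{2p'})}.
$$
As $\alpha\to0^+$, the right side tends to $p'/p=1/(p-1)$.

Next let $\kappa=\delta_1$. Then $\|g\|_{L^1}=2^{\alpha-1}\Gamma(\alpha/2)$ and, as $s\to\infty$,
$$
Y\sim\frac{\Gamma(\frac{1+\alpha}2)}{\sqrt\pi}\Big(\frac x2\Big)^{-\alpha}=\frac{c_\alpha\|g\|_{L^1}}s,\qquad c_\alpha:=\frac{\Gamma(\frac{1+\alpha}2)}{\sqrt\pi\,\Gamma(1+\frac\alpha2)}.
$$
Substitute $s=s'/\lambda$ in Lemma~\ref{lem:transfer} and let $\lambda\to0^+$. By Fatou's lemma,
$$
K_1\|g\|_{L^1}\ge\int_0^\infty\min\Big\{1,\frac{c_\alpha\|g\|_{L^1}}{s'}\Big\}^2ds'=2c_\alpha\|g\|_{L^1}.
$$
Since $c_\alpha\to1$ as $\alpha\to0^+$, we get $K_1\ge2$.

This proves the optimality statements in Theorems~\ref{thm:bounded} and \ref{thm:manifold}. The optimality of \eqref{eq:general} follows by \eqref{eq:compare}, and that of \eqref{eq:MI} is Example~\ref{ex:MI}.
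\end{proof}

\end{document}
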